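\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{de}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ep}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\title[Free boundary fluctuations in random porous media]{The order of the free boundary fluctuations for a porous-medium equation in random media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the free boundary of the equation $\p_tu=\Delta(u/\theta)^m$ in $\R^N$, $m>1$, where the porosity $\theta$ is a random field with finite range of dependence. For every bounded, compactly supported datum, we prove that at large times the free boundary deviates from the Barenblatt sphere of radius $R$ by at most a multiple of $R^{1/2}$ if $N=1$, of $\log R$ if $N=2$, and of $(\log R)^{1/N}$ if $N\ge3$. We prove matching lower bounds in every dimension for a class of independent media. In the homogenization scaling, and for nondegenerate data, the same upper bounds hold while the limit front is regular, and at most one logarithm is lost through its singularities. The arrival times converge uniformly in every stationary ergodic medium.
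\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine how far the free boundary of the solution of
\beq\label{uepeq}
\begin{cases}
\p_tu^\ep=\Delta\left(\dfrac{u^\ep}{\theta(x/\ep,\omega)}\right)^m&\text{in }\R^+\times\R^N\\
u^\ep(0,x)=u_0(x)&\text{on }\R^N
\end{cases}
\eeq
lies from its homogenized position. Here $m>1$, the datum $u_0\geq0$ is bounded with compact support, and the porosity $\theta$ is a random field of mean one, bounded between two positive constants. This is the model example of \cite{p}, with a constant exponent and with data that need not be well prepared. The homogenized problem is
\beq\label{homeq}
\p_t\ov u=\Delta\ov u^{\,m},\qquad \ov u(0,\cdot)=u_0 .
\eeq

Equations of the form $\p_tu=\Delta f(x/\ep,u)$ were homogenized by Ambrosio, Frid and Silva \cite{afs} and by Frid and Silva \cite{fs} in ergodic algebras, and by Patrizi \cite{p} in stationary ergodic media. Those theorems concern the density. They give no rate, and they do not locate the free boundary. For Hele-Shaw and Stefan problems in random media, convergence of the free boundaries was proved by Kim and Mellet \cite{km1,km2}, and the large time shape was found by Po\v z\'ar \cite{po} and by Po\v z\'ar and Vu \cite{pv}. The last paper lists optimal rates for free boundaries among the open problems of the subject. Error estimates are available for periodic Hele-Shaw flows \cite{k}, for the obstacle problem \cite{ak} and for forced geometric motions \cite{fi}. The closest sharp results that we know concern a lattice model, internal diffusion limited aggregation. Its cluster is a ball up to errors $O(\log R)$ in the plane and $O(\sqrt{\log R})$ in higher dimension \cite{jls1,jls2,ag}.

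We show that the fluctuations of a porous-medium front of radius $R$, measured in units of the microscopic scale, have order
\beq\label{FN}
F_N(R):=\begin{cases}R^{1/2}&\text{if }N=1,\\ \log R&\text{if }N=2,\\ (\log R)^{1/N}&\text{if }N\ge3.\end{cases}
\eeq
The upper bound holds in every medium with finite range of dependence, and the lower bound in a class of independent media. For $N\geq3$ this is also the order found by Shor and Yukich \cite{sy} in minimax matching. To our knowledge, no estimate of either kind was previously available for \eqref{uepeq}.

As in \cite{km1}, we integrate the equation in time. Our main tool is a comparison principle for the integrated equation. In it the time variable is doubled, and the penalization is a maximum over an auxiliary variable which represents the level of the solution. It converts an error that depends on the distance from the front into a shift of time, and it needs no regularity of the front beyond a Lipschitz arrival time and a linear lower bound on the pressure. We combine it with a corrector built scale by scale. The lower bounds come from a second doubling argument, which shows that a local increase of the porosity delays the front by a proportional amount.

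Several ingredients are classical: doubling of variables \cite{cil}, perturbed test functions \cite{e}, Calder\'on's reproducing formula, and the second moment method for mixtures of measures. Perturbing the environment to bound fluctuations from below is in the spirit of \cite{ch}. We do not treat random exponents or random permeabilities.

\subsection{Organization of the paper}
Section \ref{mainsec} contains a heuristic derivation of \eqref{FN} and the statements. Section \ref{prelsec} gathers the facts on weak solutions that we need. The comparison principle is proved in Section \ref{compsec}, and the corrector is constructed and estimated in Section \ref{corrsec}. The upper and lower bounds are proved in Sections \ref{uppersec} and \ref{lowersec}.

\section{Main results}\label{mainsec}

We write $m':=m/(m-1)$ and set
\[
w^\ep:=\left(\frac{u^\ep}{\theta(x/\ep)}\right)^m,\qquad W^\ep(t,x):=\int_0^tw^\ep(s,x)\,ds .
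\]
The function $W^\ep$ is continuous. The \emph{wetted region} at time $t$ is $\{W^\ep(t,\cdot)>0\}$; by \eqref{BC} below, it is the positivity set of $u^\ep(t,\cdot)$ up to a null set. The \emph{arrival time} is $\tau^\ep(x):=\inf\{t:W^\ep(t,x)>0\}$. We define $\ov w,\ov W,\ov\tau$ from \eqref{homeq} in the same way, and we call $\ov p:=\ov w^{1/m'}=\ov u^{m-1}$ the pressure.

\subsection{The ansatz}
This subsection is heuristic and is not used in the proofs. We look for $W^\ep$ in the form $\ov W(t+h(t,x),x)$. To first order, the shift solves
\[
\frac1m\p_th-\frac{\ov p}{\ov w^2}\,\text{div}(\ov w^2\nabla h)=1-\theta(x/\ep).
\]
Since $\ov p$ grows linearly away from the front, the associated diffusion, started on the front, spends a time of order $r$ at distance $r$ from it. In microscopic units, $h$ is therefore a sum over dyadic $r\le R$ of $r$ times an average of $1-\theta$ over a ball of radius $r$. The typical size of such a term is $r^{1-N/2}$.

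If $N=1$ the largest scale dominates. If $N=2$ all the $\log R$ scales contribute equally, and at some point of the front they add up with the same sign. If $N\geq3$ the sum converges, and its maximum comes from the largest balls on which $\theta$ is atypical throughout. These have radius $(\log R)^{1/N}$.

\subsection{Assumptions and main results}
We always assume that, for some $\Lambda\geq2$:
\begin{enumerate}
\item[({\bf H1})] almost surely $\theta$ is locally Lipschitz and $\Lambda^{-1}\le\theta\le\Lambda$; moreover $\E\theta(y)=1$ for all $y$.
\end{enumerate}
No bound on the Lipschitz constant enters the estimates. For the rates we assume:
\begin{enumerate}
\item[({\bf H2})] the restrictions of $\theta$ to two sets at distance at least $\Lambda$ are independent.
\end{enumerate}
The lower bounds are proved for the following media, which satisfy (H2) for large $\Lambda$:
\begin{enumerate}
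\item[({\bf H3})] $\theta(y)=\sum_{z\in\Z^N}X_z\prod_{i=1}^N(1-|y_i-z_i|)_+$, where the $X_z$ are independent, with common density $(x-x_-)^2(x_+-x)^2f(x)$ on $[x_-,x_+]$, and $f$ is positive and Lipschitz on this interval.
\end{enumerate}

Our first result concerns the solution of \eqref{uepeq} with $\ep=1$ at large times. Let $\beta:=1/(N(m-1)+2)$, and let $R(t)=R(1)t^\beta$ be the radius of the support of the Barenblatt solution with mass $\int u_0$. Define
\[
\cD(t):=\inf\left\{d\geq0:\ B_{R(s)-d}\subset\{W^1(s,\cdot)>0\}\subset B_{R(s)+d}\ \text{ for all }s\in[t,2t]\right\}.
\]

\begin{thm}\label{mainthm}
Assume (H1) and (H2). Let $u_0\geq0$ be bounded, compactly supported and of positive mass.
\begin{itemize}
\item[(i)] If $N\geq2$, there is a deterministic $C$ such that almost surely
\[
\cD(t)\le C\,F_N(R(t))\quad\text{for all large }t.
\]
If $N=1$, for every $\alpha>0$ there is $C$ such that, for each large $t$, this bound holds with probability at least $1-\alpha$.
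\item[(ii)] Assume also (H3), and let $N\geq1$. For every $\alpha>0$ there is $c>0$ such that
\[
\PP\big(\cD(t)\geq c\,F_N(R(t))\big)\geq1-\alpha\quad\text{for all large }t.
\]
\end{itemize}
\end{thm}

The second result concerns $\ep\to0$ and fronts of general shape. We exclude waiting times by a nondegeneracy condition of the type used in \cite{cvw}:
\begin{enumerate}
\item[({\bf H4})] $u_0^{m-1}=(p_0)_+$, where $p_0\in C^2(\R^N)$ equals $-1$ outside a compact set and $\nabla p_0\ne0$ on $\{p_0=0\}$.
\end{enumerate}
Under (H4), components of the support may merge and holes may close.

\begin{thm}\label{epthm}
Assume (H1) and (H4). Fix $t_*>0$ and set
\[
d^\ep:=\sup_{x\in\R^N}\big|\min(\tau^\ep(x),t_*)-\min(\ov\tau(x),t_*)\big|.
\]
\begin{itemize}
\item[(i)] If $\theta$ is stationary and ergodic, then $d^\ep\to0$ almost surely.
\item[(ii)] Under (H2), for every $\alpha>0$ there is $C$ such that, for each small $\ep$, with probability at least $1-\alpha$,
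\[
d^\ep\le C\,\ep F_N(1/\ep)\,|\log\ep|.
\]
\item[(iii)] The factor $|\log\ep|$ in (ii) can be omitted if, on a time interval $[0,t']$ with $t'>t_*$, the pressure is $C^3$ in $\{\ov p>0\}$ and its space-time derivatives satisfy $|D^k\ov p|\le C\ov p^{1-k}$ there for $k=1,2,3$.
\end{itemize}
\end{thm}

The hypothesis of (iii) holds, in particular, as long as $\ov p$ is $C^3$ up to the free boundary. We do not know whether the additional logarithm in (ii) is needed.

\section{Preliminary results}\label{prelsec}

Until Section \ref{stochsec}, $\theta$ is a fixed locally Lipschitz function with values in $[\Lambda^{-1},\Lambda]$. We absorb $\ep$ into $\theta$ and drop the superscripts.

\subsection{Weak solutions and their potentials}
By \cite[Theorem 5.1]{fs}, each bounded datum gives a unique bounded weak solution $u\in C([0,\infty);L^1_{loc})$ with $w\in L^2_{loc}(\R^+;H^1_{loc})$, and any two solutions satisfy $\p_t(u_1-u_2)_+\le\Delta(w_1-w_2)_+$. Testing with $e^{-\sqrt{1+|x|^2}}$ and using Gronwall's lemma gives the comparison principle. It also gives continuous dependence in $L^1_{loc}$ on uniformly bounded data. The multiples of $\theta$ are stationary solutions. Comparing $u$ with $\lambda u(\lambda^{m-1}t,x)$ for $\lambda>1$, as in \cite{bc}, we find that
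\beq\label{BC}
t^{m'}w(t,x)\ \text{ is nondecreasing in }t.
\eeq

Let $\Gamma$ be the radial fundamental solution, $\Delta\Gamma=\delta_0$. We call $U:=W+\Gamma*u_0$ the \emph{potential} of $u$. It is nondecreasing in $t$, locally Lipschitz, and
\beq\label{Ueq}
\p_tU=w,\qquad\Delta U=u=\theta w^{1/m}.
\eeq

\begin{lem}\label{maxlem}
Let $U_1,U_2$ be potentials for porosities $\theta_1,\theta_2$; either may be the zero solution. Let $\Phi,\Phi_t,\Phi_s,\Delta_x\Phi$ be continuous near $z_0=(t_0,s_0,x_0)$, where $t_0,s_0>0$. If $U_1(t,x)-U_2(s,x)-\Phi(t,s,x)$ has a local maximum at $z_0$ relative to $\{t\le t_0,\,s\le s_0\}$, then
\[
\theta_1(\Phi_t)_+^{1/m}-\theta_2(-\Phi_s)_+^{1/m}\le\Delta_x\Phi\quad\text{at }z_0.
\]
\end{lem}
\begin{proof}
Adding $|z-z_0|^4$ to $\Phi$ makes the maximum strict. Let $u_{i,n}$ be the solution with datum $u_i(0)+1/n$. It lies between two positive constants, so it solves a uniformly parabolic linear equation in divergence form with locally bounded coefficients. By \cite[Theorem III.10.1]{lsu} it is continuous for $t>0$. The functions
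\[
U_{i,n}:=W_{i,n}+\Gamma*u_i(0)+|x|^2/(2Nn)
\]
thus satisfy \eqref{Ueq} with continuous right-hand sides. They converge to $U_i$ locally uniformly, since they converge in $L^1_{loc}$ and are locally equi-Lipschitz. Hence $U_{1,n}-U_{2,n}-\Phi$ has relative maxima at points $z_n\to z_0$. At $z_n$ we have $w_{1,n}\geq\Phi_t$ and $w_{2,n}\le-\Phi_s$. Moreover $\theta_1w_{1,n}^{1/m}-\theta_2w_{2,n}^{1/m}\le\Delta_x\Phi$ there, because a function with positive continuous Laplacian has no local maximum. We let $n\to\infty$.
\end{proof}

\begin{lem}\label{monlem}
If $\theta_1\geq\theta_2$ and the data coincide, then $W_1\le W_2$. In particular,
\beq\label{crude}
\ov W(\Lambda^{-m}t,x)\le W(t,x)\le\ov W(\Lambda^mt,x).
\eeq
\end{lem}
\begin{proof}
On $[0,t_*]^2\times\R^N$ consider
\[
W_1(t,x)-W_2(s,x)-\frac{(t-s)^2}{2\sigma}-\sigma t-\sigma'\sqrt{1+|x|^2}.
\]
If its maximum exceeds $\sigma\|w_1\|_\infty^2/2$, it is attained where $t\geq s>0$. Lemma \ref{maxlem} then gives $\theta_1(a+\sigma)^{1/m}-\theta_2a^{1/m}\le N\sigma'$, with $a=(t-s)/\sigma\in[0,t_*/\sigma]$. This is impossible for small $\sigma'$. We take $s=t$, and let $\sigma'\to0$ and then $\sigma\to0$. Finally, multiplying the porosity by a constant $c$ amounts to replacing $t$ with $c^{-m}t$, which gives \eqref{crude}.
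\end{proof}

It follows that $W(t,\cdot)$ has compact support, so $U(t,\cdot)=\Gamma*u(t,\cdot)$. In particular, $U(t_1+\cdot,\cdot)$ is the potential of the solution with datum $u(t_1,\cdot)$. The lemma also shows that $W$ depends continuously on $\theta$, so the events considered below are measurable.

\subsection{The homogeneous equation}
We use the following standard facts on \eqref{homeq}, see \cite{v}. The solution is continuous for $t>0$, and up to $t=0$ if $u_0$ is continuous. It conserves mass, has bounded support on bounded time intervals, and tends to zero uniformly as $t\to\infty$. Weak sub- and supersolutions can be compared on cylinders. The pressure solves
\beq\label{peq}
\p_t\ov p=m\ov p\,\Delta\ov p+m'|\nabla\ov p|^2,
\eeq
and the positive part of a $C^2$ function defines a weak sub- or supersolution if it is one in its positivity set.

The Barenblatt solution of mass $M$ is given by $\cB^{m-1}=\frac{\beta}{2m't}(R(t)^2-|x|^2)_+$. Its potential $\cU(t,\cdot):=\Gamma*\cB(t,\cdot)$ satisfies
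\beq\label{Bpot}
\cU(t,x)-M\Gamma(x)=\int_0^t\cB^m(s,x)\,ds\qquad(x\neq0).
\eeq

The next lemma follows the arguments of \cite{cf,cvw}.

\begin{lem}\label{ndlem}
Assume (H4) and let $t_*>0$. Then $\min(\ov\tau,t_*)$ is Lipschitz, and there is $c>0$ such that $\ov p(t,x)\geq c(t-\ov\tau(x))$ for $\ov\tau(x)\le t\le t_*$.
\end{lem}
\begin{proof}
Let $A:=1+m\|\Delta p_0\|_\infty$, and choose $c_0>0$ with $|p_0|+|\nabla p_0|^2\geq4c_0$. For $t\le(\log2)/A$ we have $c_0\le p_0+c_0t+e^{-At}|\nabla p_0|^2$ on the set $\{p_0+c_0t>0\}$. Hence $e^{-At}(p_0+c_0t)_+$ is a subsolution of \eqref{peq}, and for small $h$ and $|y|\le ch$,
\beq\label{short}
e^{Ah}\ov p(h,x)\geq(p_0(x)+c_0h)_+\geq(p_0(x+y))_+ .
\eeq
The function $e^{Ah}\ov p(e^{Ah}t+h,x)$ solves \eqref{peq}, so it dominates $\ov p(t,x+y)$. By \eqref{BC} there is then $L\geq1$ such that
\beq\label{cone}
\ov p(t,x+y)\le C\,\ov p(t+Lr,x)\qquad\text{for }t\le t_*+1,\ |y|\le r,\ r\text{ small}.
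\eeq
This shows that $\min(\ov\tau,t_*)$ is $L$-Lipschitz.

Let $t_1:=\ov\tau(x)<t_*$ and $t':=(t_1-Lr)_+$. We claim that $\ov p(t,x+y)\geq cr$ for some $t\in[t',t_1+r]$ and $|y|\le r$. If $\ov p(t',\cdot)$ does not vanish in $B_r(x)$, then $t'=0$, and the claim follows from \eqref{short} with $h=r$. Otherwise put $d:=t_1+r-t'\le(L+1)r$. For small $c$, the function
\[
\frac{cr^2}{d}\left(\frac{t-t'}d+\frac{2|y|^2}{r^2}-1\right)_+
\]
is a supersolution in $[t',t_1+r]\times B_r$. It vanishes at $(t_1+r,0)$, while $\ov p(t_1+r,x)>0$. So $\ov p(t,x+y)$ exceeds it somewhere on the lateral boundary, which proves the claim.

By \eqref{cone} and \eqref{BC} we get $\ov p(t_1+(L+1)r,x)\geq cr$ for all small $r$. Later times are covered by \eqref{BC}.
\end{proof}

\section{A comparison principle with two times}\label{compsec}

Fix a radial $\eta\in C_c^\infty(B_1)$ with $\int\eta=1$ and $\int|x|^2\eta=0$. We write $\eta^\rho:=\rho^{-N}\eta(\cdot/\rho)$ and $f_\rho:=f*\eta^\rho$. If $f$ is $1$-Lipschitz, then
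\beq\label{moll}
\begin{gathered}
|f-f_\rho|+|\rho\p_\rho f_\rho|+|\rho^2\p_\rho^2f_\rho|\le C\rho,\\
|\nabla f_\rho|+|\rho\p_\rho\nabla f_\rho|+|\rho\Delta f_\rho|\le C.
\end{gathered}
\eeq
We shall compare a potential $U$ with approximate solutions of the following kind.

\begin{de}\label{profdef}
A \emph{profile} is a continuous function $V(s,x)$ on $[s_1,s_2]\times\R^N$ such that $\tilde w:=\p_sV\geq0$ and $\Delta V$ are continuous and, with $\tilde p:=\tilde w^{1/m'}$:
\begin{itemize}
\item[(i)] $\tilde p\le\Lambda$, and $\Delta V=\tilde\theta\,\tilde w^{1/m}$ for a function $\tilde\theta(s,x)\in[\Lambda^{-1},\Lambda]$;
\item[(ii)] there is a $\Lambda$-Lipschitz function $\tau$ such that $0\le s-\tau(x)\le\Lambda\tilde p(s,x)$ wherever $\tilde p>0$;
\item[(iii)] $V(s,\cdot)=U(0,\cdot)$ outside a bounded set independent of $s$.
\end{itemize}
A $C^2$ function $\cE:\R^N\times[\ell,\infty)\to(0,3]$ is \emph{$\lambda$-admissible} if
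\beq\label{adm}
-\tfrac54\cE\le r\p_r\cE\le-\tfrac14\cE,\qquad|r^j\p_r^j\nabla^k\cE|\le\Lambda(\lambda r)^{-k}\cE\quad(j+k\le2).
\eeq
\end{de}

\begin{prop}\label{compprop}
There are $\lambda\geq1$ and $C$, depending only on $N,m,\Lambda$, with the following property. Let $V$ be a profile on $[0,s_*]$, let $0<\ell\le1/2$, and assume one of the following.
\begin{itemize}
\item[(a)] $\cE$ is $\lambda$-admissible, and $|\tilde\theta-\theta|\le\Lambda\cE(x,\ell+\tilde p)$ wherever $\tilde p>0$.
\item[(b)] $\cE=\ell/r$ and $\tilde\theta=1$. There is $\phi\in C^1(\R^N)$ with $|\nabla\phi|\le\ell$ and $\Delta\phi=\theta-1$ in an open set, outside of which $U(t,\cdot)=V(s,\cdot)$ for all $s\le s_*$ and $t\le s_*+1$.
\end{itemize}
Set $\delta:=\ell+\sup_x\int_\ell^1\cE(x,r)\,dr$ and suppose that $C\delta\le1$. Then
\begin{align*}
U(0,\cdot)\le V(0,\cdot)\quad&\Longrightarrow\quad U(t,\cdot)\le V(t+C\delta,\cdot)\quad\text{for }0\le t\le s_*-C\delta,\\
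U(0,\cdot)\geq V(0,\cdot)\quad&\Longrightarrow\quad U(s+C\delta,\cdot)\geq V(s,\cdot)\quad\text{for }0\le s\le s_* .
\end{align*}
\end{prop}

\begin{proof}
We prove the two implications together; upper signs refer to the first. In case (a) we put $\phi=0$. We shall choose three large constants $B$, $\mu$ and $\lambda\geq\mu$, in this order. Constants denoted by $C_B$ may depend on $B$, but not on $\mu$ or $\lambda$.

\smallskip
{\bf Step 1. The penalization.}
Let $v_*:=(2+3B)\Lambda^{m'}$. To $v\in[0,v_*]$ we associate
\[
p:=v^{1/m'},\qquad r:=\ell+p\le r_*:=\ell+v_*^{1/m'}.
\]
Choose $C_0$ with $|\tau-\tau_\rho|\le C_0\rho$ for all $\rho>0$. Let $\psi$ be a smooth odd function such that $\psi'$ has compact support, $0\le\psi'\le1$, and $\psi'=1$ on $[-C_0-1,C_0+1]$. Set
\[
Z(s,x,r):=\mu r\,\psi\left(\frac{s-\tau_{\mu r}(x)}{\mu r}\right).
\]
Set $\vartheta:=B\cE/(1+B\cE)$ for the upper sign, and $\vartheta:=B\cE$ for the lower sign. With a constant $\delta_1$ fixed below and a small $\sigma>0$, define
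\begin{align*}
h(s,x,r)&:=\delta_1+\lambda\int_r^{r_*}\cE(x,r')\,dr'+\vartheta Z\pm\frac{\phi-\phi_{\mu r}}{r},\\
\Psi(t,s,x,v)&:=v\big[\pm(t-s)+h(s,x,r)\big]+\sigma\sqrt v,\\
\cP(t,s,x)&:=\max_{0\le v\le v_*}\Psi(t,s,x,v)\geq0 .
\end{align*}

By \eqref{moll}, we have $0\le Z_s\le1$, $|r^j\p_r^jZ|\le C\mu r$ for $j\le2$, $|\nabla Z|+r|\nabla Z_r|\le C$ and $|\Delta Z|\le C/(\mu r)$. If $h_1$ denotes the sum of the last two terms of $h$, it follows that
\beq\label{h1}
|r^j\p_r^jh_1|\le C_B\,\mu r\cE\qquad(j\le2).
\eeq
By \eqref{adm}, $\cE(x,r')\le(r/r')^{1/4}\cE(x,r)$ for $r'\geq r$. Therefore
\[
\lambda\int_r^{r_*}|\nabla\cE|\,dr'\le C\cE,\qquad\lambda\int_r^{r_*}|\Delta\cE|\,dr'\le\frac{C\cE}{\lambda r}.
\]
Since $\lambda\geq\mu$, we obtain
\beq\label{hx}
|\nabla h|+r|\nabla h_r|\le C_B\cE,\qquad\left|\Delta h\mp\frac{\Delta\phi}r\right|\le\frac{C_B\cE}{\mu r}.
\eeq
Next,
\[
\Psi_v=\pm(t-s)+h+\frac p{m'}h_r+\frac{\sigma}{2\sqrt v},\qquad
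\Psi_{vv}\le\frac p{m'v}\left[\Big(1+\frac1{m'}\Big)h_r+\frac p{m'}h_{rr}\right].
\]
By \eqref{adm}, the integral term of $h$ contributes at most $-\frac34\lambda\cE$ to the last bracket. By \eqref{h1}, if $\lambda$ is large in terms of $B$ and $\mu$,
\beq\label{concave}
\Psi_{vv}\le-\frac{\lambda p\,\cE}{2m'v}.
\eeq
So the maximizer $v$ is unique, and it is positive thanks to the term $\sigma\sqrt v$. Consequently $\cP$ is $C^1$ in $(t,s)$, and its derivatives are those of $\Psi$ at the maximizer.

As $\cE$ decreases in $r$, both $r\cE$ and $\int_r^{r_*}\cE\,dr'$ are at most $C_B\delta$. We take for $\delta_1$ a multiple of $\delta$ so large that $h$ and $h+ph_r/m'$ lie in $[0,2\delta_1]$. For small $\sigma$, the maximizer then satisfies
\beq\label{ends}
v=v_*\ \text{ if }\pm(t-s)\geq0,\qquad v<v_*\ \text{ if }\pm(t-s)\le-3\delta_1 .
\eeq
We claim that
\[
J(t,s,x):=\pm\big(U(t,x)-V(s,x)\big)-\cP(t,s,x)\le0
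\]
for $0\le s\le s_*$ and $0\le t\le s_*\mp3\delta_1$. The proposition follows from this, because $\cP\le\sigma\sqrt{v_*}$ when $\pm(t-s)=-3\delta_1$, and $\sigma$ is arbitrary.

\smallskip
{\bf Step 2. The maximum point.}
Suppose that the claim fails. Since $U-V$ vanishes for large $|x|$, the function $J$ has a positive maximum at some $(t_0,s_0,x_0)$. In case (b), $x_0$ lies in the set where $\Delta\phi=\theta-1$. From now on $v$ is the maximizer at this point, and $p,r,\cE,\tilde w$ and the other quantities are evaluated there.

With the upper sign, $t_0>0$ because $U(0,\cdot)\le V(s,\cdot)$. If $v=v_*$, then $J_s=v_*(1-h_s)-\tilde w>0$, since $1-h_s\geq1/(1+3B)$. This forces $s_0=s_*$ and contradicts \eqref{ends}. So $v<v_*$, and $s_0>t_0$ by \eqref{ends}.

With the lower sign, $s_0>0$ because $V(0,\cdot)\le U(t,\cdot)$. Hence $0\le J_s=\tilde w-v(1+h_s)$. So $v\le\tilde w<v_*$, and $t_0>s_0$ by \eqref{ends}.

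In both cases $t_0,s_0>0$, $\Psi_v=0$ and $J_s\geq0$. With $y:=\tilde w/v$, the last inequality reads
\beq\label{ycond}
\pm(1-y)\geq\vartheta Z_s\geq0 .
\eeq

We now freeze $s=s_0$. For $(t,x)$ near $(t_0,x_0)$ the maximizer is close to $v$, and \eqref{concave} gives
\[
\cP(t,s_0,x)\le\Psi(t,s_0,x,v)+\frac{2m'v}{\lambda p\,\cE}\,\Psi_v(t,s_0,x,v)^2 .
\]
By \eqref{hx}, $|\Psi_v(t,s_0,x,v)|\le|t-t_0|+C_B\cE|x-x_0|$. Since $v/p=v^{1/m}$, the function $\cP$ is touched from above at $(t_0,x_0)$ by
\[
\Psi(t,s_0,x,v)+\frac{C_B}\lambda v^{1/m}\cE\,|x-x_0|^2+C'(t-t_0)^2
\]
for some $C'$. We apply Lemma \ref{maxlem} to $U$ and the zero solution, including $V(s_0,\cdot)$ in the test function. Dividing by $v^{1/m}$ and using \eqref{hx}, we find
\beq\label{visc}
\pm\big(\hat\theta-\tilde\theta y^{1/m}\big)\le\frac{C_B\cE}\mu,\qquad\text{where }\hat\theta:=\theta-\frac pr\Delta\phi .
\eeq
In case (a), $\hat\theta=\theta$. In case (b), $\hat\theta=1+\frac\ell r(\theta-1)$. In both cases $\hat\theta\in[\Lambda^{-1},\Lambda]$.

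\smallskip
{\bf Step 3. The contradiction.}
If $y^{1/m}\notin[(2\Lambda^2)^{-1},2\Lambda^2]$, then by \eqref{ycond} the left-hand side of \eqref{visc} is at least $1/(2\Lambda)\geq\cE/(6\Lambda)$.

Otherwise $\tilde p$ is comparable to $p$, with constants independent of $B$. By (a) and \eqref{adm}, or directly in case (b), we then have $|\hat\theta-\tilde\theta|\le C\cE$. Moreover, if $\mu$ is large,
\[
|s_0-\tau_{\mu r}(x_0)|\le\Lambda\tilde p+C_0\mu r\le(C_0+1)\mu r,
\]
so that $Z_s=1$. Now \eqref{ycond} gives $\pm(1-y^{1/m})\geq cB\cE$. Hence the left-hand side of \eqref{visc} is at least $(cB-C)\cE$, with $c$ and $C$ independent of $B$.

We choose $B$ so that $cB-C\geq1$, and then $\mu>6\Lambda C_B$. This contradicts \eqref{visc}.
\end{proof}

\section{The corrector}\label{corrsec}

\subsection{A multiscale size of the noise}
Fix $L\geq1$ and $0<\ep\le1/4$, and put $\xi:=(\theta-1){\bf 1}_{B_L}$. Constants may now depend on $L$. With $q:=8N$ and $\lambda\geq1$, define
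\beq\label{edef}
e_\lambda(x,r):=r^{-1/4}\left(\int_0^\infty\!\!\int_{\R^N}\frac{\rho^{5q/4}\,|\xi_\rho(y)|^q}{(r^2+\rho^2+\lambda^{-2}|x-y|^2)^{q/2}}\,\frac{dy\,d\rho}{\rho^{N+1}}\right)^{1/q}.
\eeq
The integral converges because $|\xi_\rho|\le C\min(1,\rho^{-N})$. Differentiating under the integral sign shows that $e_\lambda$ satisfies \eqref{adm}, with a dimensional constant in place of $\Lambda$. We write $e:=e_1$ and note that $e\le e_\lambda\le\lambda e$. The quantity that will measure the error is
\[
K:=\ep+\sup_{x\in\R^N}\int_\ep^1e(x,r)\,dr .
\]
Since $e$ decreases in $r$,
\beq\label{eK}
e(x,r)\le\frac{2K}{\min(r,1)}\qquad\text{for }r\geq2\ep .
\eeq
Let $b(x,\rho):=\rho^{-N}\int_{B_\rho(x)}|\xi_\rho|$. Restricting \eqref{edef} to $|x-y|\le\rho\le r$ and using H\"older's inequality, we get
\beq\label{be}
\int_0^r\Big(\frac\rho r\Big)^2b(x,\rho)\,\frac{d\rho}\rho\le Ce(x,r).
\eeq

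The radial function $2\,\text{div}(x\eta)$ has vanishing integral and second moment. It therefore equals $\Delta^2k$ for some radial $k\in C_c^\infty(B_1)$. Set $\varphi(\cdot,\rho):=\rho^{4-N}k(\cdot/\rho)*\xi_\rho$. Then
\[
\Delta^2\varphi=-\rho\p_\rho(\xi*\eta^\rho*\eta^\rho),\qquad|\nabla^j\varphi|\le C\rho^{4-j}b\quad(j\le4).
\]
Fix a smooth nondecreasing $\zeta$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$. An integration by parts in $\rho$ and \eqref{be} give
\beq\label{repr}
\left|\xi(x)-\int_0^\infty\zeta(r/\rho)\,\Delta^2\varphi(x,\rho)\,\frac{d\rho}\rho\right|\le Ce(x,r)\qquad(|x|\neq L).
\eeq
The integral is improper at $\rho=0$. It converges boundedly, and locally uniformly where $\xi$ is continuous.

\begin{lem}\label{philem}
There is $\phi\in C^1(\R^N)$ such that $\Delta\phi=\xi$ and $|\nabla\phi|\le CK$.
\end{lem}
\begin{proof}
Let $G$ be the difference in \eqref{repr} for $r=1$. It is supported in $B_{L+2}$, and $|G|\le CK$. Set
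\[
\phi:=\Gamma*G+\int_0^\infty\zeta(1/\rho)\,\Delta\varphi(\cdot,\rho)\,\frac{d\rho}\rho .
\]
Then $\Delta\phi=\xi$ and $|\nabla\phi|\le CK+C\int_0^1b\,d\rho$. The part of this integral with $\rho\le\ep$ is at most $C\ep$. The rest is at most $CK$, as we see by integrating \eqref{be} over $r\in[\ep,2]$.
\end{proof}

\subsection{Regular profiles}
Case (b) of Proposition \ref{compprop} and Lemma \ref{philem} lead to a time shift $K|\log K|$. For regular profiles the logarithm can be removed.

\begin{prop}\label{regprop}
Let $\ov V$ be a profile on $[s_1,s_2]$, and write $\ov w,\ov p,\ov\theta$ for the functions of Definition \ref{profdef}. Assume that $\ov p(s,\cdot)$ is supported in $B_L$, and that in $\{\ov p>0\}$ the function $\ov p$ is $C^3$ and
\[
|\ov\theta-1|\le\Lambda\ep,\qquad|D^k\ov p|\le\Lambda\ov p^{1-k}\quad(k=1,2,3).
\]
There are $K_0>0$ and $C$, depending only on $N,m,\Lambda,L$, such that if $K\le K_0$, $t\geq0$, $s_0\geq s_1+CK$ and $s_0+t+CK\le s_2$, then
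\begin{align*}
U(0,\cdot)\le\ov V(s_0,\cdot)\quad&\Longrightarrow\quad U(t,\cdot)\le\ov V(s_0+t+CK,\cdot),\\
U(0,\cdot)\geq\ov V(s_0,\cdot)\quad&\Longrightarrow\quad U(t+CK,\cdot)\geq\ov V(s_0+t,\cdot).
\end{align*}
\end{prop}
\begin{proof}
Let $\ell:=C_1K$, where $C_1$ is large and will be fixed last. Define
\[
a(s,x,\rho):=\ov w^{1/m}\zeta(\ov p/\ell)\,\zeta(\ov p/\rho),\qquad
\chi:=\int_0^\infty\big(a\,\Delta\varphi-2\nabla a\cdot\nabla\varphi\big)\,\frac{d\rho}\rho .
\]
The function $a$ vanishes unless $\ov p\geq\max(\ell,\rho)$, and $|D^ka|\le C\ov w^{1/m}\ov p^{-k}$ for $k\le3$. The second term of the integrand is chosen so that the third derivatives of $\varphi$ cancel:
\[
\Delta(a\Delta\varphi-2\nabla a\cdot\nabla\varphi)=a\Delta^2\varphi+\Delta a\,\Delta\varphi-4\nabla^2a:\nabla^2\varphi-2\nabla\Delta a\cdot\nabla\varphi .
\]
Write $\hat e:=e(x,\ov p){\bf 1}_{\{\ov p\geq\ell\}}$. By \eqref{be} and \eqref{repr},
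\beq\label{chi}
|\chi|\le C\ov w\,\ov p\,\hat e,\qquad|\p_s\chi|\le C\ov w\,\hat e,\qquad\big|\Delta\chi-\zeta(\ov p/\ell)\,\xi\,\ov w^{1/m}\big|\le C\ov w^{1/m}\hat e .
\eeq
By \eqref{eK}, $\hat e\le C/C_1$ is small. Also $1+\zeta(\ov p/\ell)\xi$ lies in $[\Lambda^{-1},\Lambda]$, and equals $\theta$ where $\ov p\geq2\ell$. Hence $V:=\ov V+\chi$ is a profile, with a larger constant in place of $\Lambda$. Its function $\tilde p$ is comparable to $\ov p$, and
\[
|\tilde\theta-\theta|\le C\big(\hat e+{\bf 1}_{\{\ov p\le2\ell\}}+\ep\big)\le C\cE(x,\ell+\tilde p),
\]
where
\[
\cE(x,r):=e_\lambda(x,r)+(\ell/r)^{5/4}+\ell r^{-1/4}.
\]
These constants depend neither on $C_1$, once it is large, nor on $\lambda$. We take the corresponding $\lambda$ from Proposition \ref{compprop}, and then $C_1$ so large that $e_\lambda\le1$ for $r\geq\ell$. Thus $\cE$ is $\lambda$-admissible, and $\delta\le C\ell$.

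Finally, $|\chi|\le CK\ov w$ by \eqref{chi} and \eqref{eK}. Where $\chi\neq0$ we have $\ov p\geq\ell$, so $\ov p$ changes by a factor at most $2$ during a time $\ell/(2\Lambda)$. For large $C_1$ this gives
\[
\ov V(s-\ell,\cdot)\le V(s,\cdot)\le\ov V(s+\ell,\cdot)
\]
whenever the times involved lie in $[s_1,s_2]$. It remains to apply case (a) of Proposition \ref{compprop} to $V(s_0\pm\ell+\cdot,\cdot)$.
\end{proof}

\subsection{Stochastic estimates}\label{stochsec}
We return to the random medium. We write $K_\ep$ for the value of $K$ when $\xi=(\theta(\cdot/\ep)-1){\bf 1}_{B_L}$.

\begin{lem}\label{stochlem}
Assume (H1). If $\theta$ is stationary and ergodic, then $K_\ep\to0$ almost surely. Under (H2), for small $\ep$,
\[
\E K_\ep\le C\ep^{1/2}\quad\text{if }N=1,\qquad\PP\big(K_\ep>C\ep F_N(1/\ep)\big)\le\ep\quad\text{if }N\geq2 .
\]
\end{lem}
\begin{proof}
Integrating first in $y$ in \eqref{edef}, we have the deterministic bound
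\beq\label{edet}
e(x,r)^q\le Cr^{-q/4}\int_0^\infty\rho^{5q/4-N}(r+\rho)^{N-q}\,\|\xi_\rho\|_\infty^q\,\frac{d\rho}\rho .
\eeq
In particular $e\le Cr^{-1/4}$. In the ergodic case, Birkhoff's theorem shows that almost surely $\xi\to0$ weakly-$*$, so $\|\xi_\rho\|_\infty\to0$ for every $\rho$. Dominated convergence then gives $K_\ep\to0$.

We also deduce from \eqref{edet} that, for any $\ell>0$,
\beq\label{edet2}
\begin{gathered}
\text{if }\ \|\xi_\rho\|_\infty\le C\min\big(1,(\ell/\rho)^{3/2}\big)\ \text{ for all }\rho,\\
\text{then }\ e\le C\min\big((\ell/r)^{1/4},(\ell/r)^{9/8}\big)\ \text{ and }\ \int_0^\infty e\,dr\le C\ell .
\end{gathered}
\eeq

Assume now (H2). Let $f$ be deterministic, with $|f|\le1$ and support in a ball of radius $\rho$. Split $\R^N$ into cubes of side $\Lambda\ep$, and these into $2^N$ families of mutually independent cubes. Hoeffding's inequality gives
\beq\label{hoeff}
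\Big\|\int\xi f\Big\|_{L^n(\PP)}\le C\sqrt n\,(\ep\rho)^{N/2}\qquad(n\geq1);
\eeq
for $\rho\le\ep$ this bound is trivial.

\smallskip
\emph{The case $N\geq3$.} Let $\ell:=\ep|\log\ep|^{1/N}$. By \eqref{hoeff}, the inequality $|\xi_\rho(y)|\le C(\ell/\rho)^{N/2}$ fails at a given $(y,\rho)$ with probability at most $\ep^n$, where $n$ is as large as we wish if $C$ is large. We use it on a net of mesh $\ep^{N+1}$ in $\{\ep\le\rho\le1/\ep,\ |y|\le L+\rho\}$, where $\xi_\rho(y)$ is $C/\ep$-Lipschitz. For the other values of $\rho$ we use $|\xi_\rho|\le C\min(1,\rho^{-N})$. Thus the hypothesis of \eqref{edet2} holds with probability at least $1-\ep$.

\smallskip
\emph{The case $N=1$.} Here $q=8$, and $\xi_\rho$ is supported in an interval of length $C(1+\rho)$. Dropping $|x-y|$ from \eqref{edef}, we get for $r\le1$
\[
\E\sup_xe(x,r)^8\le Cr^{-2}\ep^4\int_0^\infty\frac{\rho^{4}(1+\rho)}{(r+\rho)^8}\,d\rho\le C\ep^4r^{-5}.
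\]
So $\E\sup_xe(x,r)\le C\ep^{1/2}r^{-5/8}$, which is integrable in $r$.

\smallskip
\emph{The case $N=2$.} Fix $x\in B_{2L}$. Let $r_j:=2^j\Lambda\ep$ and $A_j:=\{r_j\le|y-x|<2r_j\}$ for $j\geq0$. At most $C|\log\ep|$ of these annuli meet $B_L$. The quantity $\int_\ep^1e(x,r)\,dr$ is a seminorm of $\xi$. By \eqref{edet2}, its value on $\xi{\bf 1}_{B_{r_0}(x)}$ is at most $C\ep$. Let $Y_j$ be its value on $\xi{\bf 1}_{A_j}$.

By \eqref{hoeff},
\[
\|(\xi{\bf 1}_{A_j})_\rho(y)\|_{L^n(\PP)}\le C\sqrt n\,\ep\min(\rho,r_j)\,\rho^{-2}.
\]
This function of $y$ is supported in a set of area $C(\rho+r_j)^2$, on which $\rho+|x-y|\geq r_j$. For $n\geq q=16$, Minkowski's inequality therefore gives
\begin{align*}
\|Y_j\|_{L^n(\PP)}&\le C\sqrt n\,\ep\int_0^\infty\frac{r^{-1/4}\,dr}{r+r_j}\left(\int_0^\infty\Big[\frac{\min(\rho,r_j)}{\rho^{3/4}}\Big]^{16}\Big(1+\frac{r_j}\rho\Big)^2\frac{d\rho}\rho\right)^{1/16}\\
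&\le C\sqrt n\,\ep .
\end{align*}
Hence $\E\exp(Y_j/\ep)\le C$. The variables $Y_j$ with $j$ of a given parity are independent. By Chernoff's bound, $\sum_jY_j\le C\ep|\log\ep|$ with probability at least $1-\ep^4$.

For $|x-x'|\le\ep\le r$ we have $e(x,r)\le Ce(x',r)$. For $|x|\geq2L$ and $r\le1$ we have $e(x,r)\le Ce(0,r)$. A union bound over an $\ep$-net of $B_{2L}$ completes the proof.
\end{proof}

\section{Proof of the upper bounds}\label{uppersec}

\subsection{Proof of Theorem \ref{epthm}}
By Lemma \ref{ndlem}, after enlarging $\Lambda$, the potential $\ov U$ of \eqref{homeq} is a profile on $[0,t_*+1]$, with $\tilde\theta=1$. By \eqref{crude} we can choose a deterministic $L$ such that $W^\ep(t,\cdot)$ and $\ov W(t,\cdot)$ are supported in $B_L$ for $t\le t_*+2$. If $K_\ep$ is small, Lemma \ref{philem} and case (b) of Proposition \ref{compprop}, with $\ell=CK_\ep$, give
\beq\label{sandwich}
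\ov W((t-\delta)_+,\cdot)\le W^\ep(t,\cdot)\le\ov W(t+\delta,\cdot)\qquad(0\le t\le t_*),
\eeq
with $\delta=CK_\ep|\log K_\ep|$. This implies $d^\ep\le\delta$. Statements (i) and (ii) now follow from Lemma \ref{stochlem}.

Under the hypothesis of (iii) we use Proposition \ref{regprop}, with $\ov V=\ov U$ and $s_0=CK_\ep$. We have $U^\ep(0,\cdot)\le\ov U(s_0,\cdot)$, and $U^\ep(\Lambda^ms_0,\cdot)\geq\ov U(s_0,\cdot)$ by \eqref{crude}. Hence \eqref{sandwich} holds with $\delta=CK_\ep$. \qed

\subsection{Proof of Theorem \ref{mainthm} (i)}
Let $U$ be the potential of the solution with $\ep=1$. Let $M:=\int u_0$, and let $u_0$ be supported in $B_{r_0}$. The function $\Pi:=\Gamma*u_0-M\Gamma$ is harmonic for $|x|>r_0$, and $|\nabla^k\Pi|\le C_k|x|^{1-N-k}$ for $|x|\geq2r_0$. For large $t$ we set
\[
\ov V(t,x):=\cU(t,x)+\zeta\big(4|x|/R(t)\big)\,\Pi(x).
\]
By \eqref{Bpot},
\beq\label{outer}
\ov V(t,x)-U(0,x)=\int_0^t\cB^m(s,x)\,ds\qquad\text{for }|x|\geq R(t)/2 .
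\eeq

For $S>0$ and $\ep:=S^{-\beta}$, the function $\ep^{-N}u(St,x/\ep)$ solves \eqref{uepeq} with datum $\ep^{-N}u_0(\cdot/\ep)$. This rescaling leaves $\cB$ invariant, and it turns $\Pi$ into a function which, with its derivatives, is $O(\ep)$ away from the origin. The derivatives of the cutoff are supported where $\cB$ is bounded below. So, for large $S$, the rescaled $\ov V$ satisfies the hypotheses of Proposition \ref{regprop} on $[1/2,3]$. We can take $\tau(x)=\min\{(|x|/R(1))^{1/\beta},4\}$, and the constants do not depend on $S$.

We need two facts to start an iteration. First, for large $t$,
\beq\label{inner}
\ov V(t,\cdot)>U(0,\cdot)\ \text{ in }B_{R(t)},\qquad\ov V(t,\cdot)=U(0,\cdot)\ \text{ outside }B_{R(t)}.
\eeq
By \eqref{outer} it is enough to consider $|x|\le R(t)/2$. After rescaling with $S=t$, the difference is at least
\[
\cU(1,x)-M\Gamma(|x|+\ep r_0)-C\ep .
\]
As $\ep\downarrow0$, this increases to a positive function on the compact set $\{|x|\le R(1)/2\}$. It is therefore positive there for small $\ep$.

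Second, for each large $t$ there is $t'$ with $U(t',\cdot)\geq\ov V(t,\cdot)$. Indeed, $U(t',\cdot)\geq\Gamma*\ov u(\Lambda^{-m}t',\cdot)$ by \eqref{crude}. Since $\ov u$ has mass $M$ and tends to zero uniformly, the infimum of the right-hand side tends to $0$ if $N\geq3$, and to $+\infty$ if $N\le2$. On the closure of $B_{R(t)}$ the function $\ov V(t,\cdot)$ is continuous, and it is negative if $N\geq3$. Outside this ball we use \eqref{inner}.

Let $\ep_k:=2^{-\beta k}$. By Lemma \ref{stochlem} and the Borel--Cantelli lemma, almost surely there is a large $k_0$ such that $K_{\ep_k}\le K_0$ and $CK_{\ep_k}\le1/2$ for all $k\geq k_0$, where $K_0$ and $C$ come from Proposition \ref{regprop}. Extend $U$ by $U(0,\cdot)$ to negative times. By the two facts above, there is a finite $a_{k_0}\geq0$ such that
\[
U(2^k-a_k,\cdot)\le\ov V(2^k,\cdot)\le U(2^k+a_k,\cdot)
\]
for $k=k_0$. Suppose that this holds for some $k$. We apply Proposition \ref{regprop}, rescaled with $S=2^k$ and with $s_0=1$, to the solutions started at times $(2^k-a_k)_+$ and $2^k+a_k$. We obtain
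\[
U(s-a_{k+1},\cdot)\le\ov V(s,\cdot)\le U(s+a_{k+1},\cdot)\quad\text{for }2^k\le s\le2^{k+1},
\]
where $a_{k+1}:=a_k+C2^kK_{\ep_k}$. By induction this holds for all $k\geq k_0$.

Set $a(t):=a_{k_0}+C\sum_{k\geq k_0,\ 2^k\le4t}2^kK_{\ep_k}$. For large $t$ we have $a(t)\le t/2$, because $K_{\ep_k}\to0$ almost surely, and then
\beq\label{final}
\ov V(s-a(t),\cdot)\le U(s,\cdot)\le\ov V(s+a(t),\cdot)\qquad\text{for }t\le s\le2t .
\eeq
Together with \eqref{inner}, this gives $\cD(t)\le Ca(t)R(t)/t$.

If $N\geq2$, almost surely $K_{\ep_k}\le C\ep_kF_N(1/\ep_k)$ for all large $k$. Since $\beta<1/2$, the sum defining $a(t)$ is dominated by its last term, and the finite random constant is negligible. Hence
\beq\label{abound}
a(t)\le C\,t\,F_N(R(t))/R(t)
\eeq
for all large $t$, with $C$ deterministic. If $N=1$, the expectation of the sum is at most $CtR(t)^{-1/2}$. By Markov's inequality, \eqref{abound} holds with probability at least $1-\alpha$ for each large $t$, with $C=C(\alpha)$. \qed

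\section{Proof of the lower bounds}\label{lowersec}

\subsection{The delay caused by a larger porosity}
We fix $t_0=3/2$ and a point $x_0$, and write $Q_r:=\{|t-t_0|\le r,\ |x-x_0|\le r\}$.

\begin{lem}\label{delaylem}
Let $W_\pm$ correspond to the same datum and to porosities $\theta_\pm\in[\Lambda^{-1},\Lambda]$. Let $0<r\le1/4$, $0\le a\le1/4$ and $\kappa,S>0$. Assume that $\theta_+\geq\theta_-+\kappa$ in $B_r(x_0)$, and that
\[
w_+\le Sr^{m'},\qquad W_+(t,x)\le W_-(t-a,x)\qquad\text{in }Q_r .
\]
Then there is $c>0$, depending only on $N,m,\Lambda,S$, such that
\[
W_+(t,x)\le W_-(t-a-c\kappa r,x)\qquad\text{in }Q_{cr}.
\]
\end{lem}
\begin{proof}
Let $\kappa':=\kappa/(2\Lambda)\le1/2$ and $H:=\nu\kappa'r$, where $\nu\in(0,1/8)$ will be small. For $\sigma>0$ define
\begin{gather*}
h:=H+\kappa'(t-t_0)-3H\frac{|x-x_0|^2}{r^2},\qquad z:=\frac{(t-s-a-h)_+}H,\\
\Phi:=Sr^{m'}Hz^{m'+1}+\sigma t .
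\end{gather*}
We consider $W_+(t,x)-W_-(s,x)-\Phi$ on the set
\[
-2\nu r\le t-t_0\le\nu r,\qquad|s+a-t_0|\le r,\qquad|x-x_0|\le r .
\]
On this set $h\le2H$ and, by the hypotheses,
\[
W_+(t,x)-W_-(s,x)\le Sr^{m'}(t-s-a)_+ .
\]
Suppose that there is a positive maximum. At the maximum point we have $t-s-a>0$ and
\[
Hz^{m'+1}<t-s-a\le Hz+h .
\]
It follows that $z<2$, so $t-s-a\le4H$ and $s$ is an interior point. It also follows that $h>-H$, for otherwise $z>1$ and $z^{m'+1}<z$. Hence $|x-x_0|<r$ and $t>t_0-2\nu r$.

Lemma \ref{maxlem} therefore applies. With $v:=(m'+1)S(rz)^{m'}$ it gives
\[
\theta_+\big((1-\kappa')v+\sigma\big)^{1/m}-\theta_-v^{1/m}\le\Delta\Phi\le CS\nu\kappa'(rz)^{m'-1}.
\]
Since $m'/m=m'-1$, the left-hand side is strictly larger than
\[
\tfrac\kappa2v^{1/m}\geq\tfrac\kappa2S^{1/m}(rz)^{m'-1}.
\]
This is a contradiction if $\nu$ is small. So $W_+(t,x)-W_-(s,x)\le\Phi$ on the whole set. In $Q_{\nu r/4}$ we have $h\geq H/2$. We take $s=t-a-H/2$ and let $\sigma\to0$.
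\end{proof}

\subsection{Proof of Theorem \ref{mainthm} (ii)}
We rescale with $S=t$ as in Section \ref{uppersec}, so that $\ep=t^{-\beta}$, and we put $\delta_\ep:=\ep F_N(1/\ep)$. Fix $\alpha>0$. By \eqref{final} and \eqref{abound} there is $C_1$ such that, for large $t$, with probability at least $1-\alpha$,
\beq\label{good}
U(s,\cdot)\le\ov V(s+C_1\delta_\ep,\cdot)\qquad\text{for }1\le s\le2 .
\eeq
Let $G$ be the set of sequences $(X_z)$ for which \eqref{good} holds and $\ep\cD(t)\le c_*\delta_\ep$. It suffices to show that $\PP(G)\le2\alpha$ for a small $c_*>0$ and all large $t$.

Let $|x_0|=R(3/2)$, and let $r$ be less than a small constant. On $G$, the inequality \eqref{good} and \eqref{outer} give $W\le C(r+\delta_\ep)^{m'+1}$ in $Q_{2r}$. By \eqref{BC} it follows that
\beq\label{wbound}
w\le C(1+\delta_\ep/r)^{m'+1}r^{m'}\qquad\text{in }Q_r .
\eeq

\smallskip
{\bf Step 1. Modified media.}
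Write $X_z=x_-+(x_+-x_-)Y_z$, and fix an integer $k\geq1/\alpha$. Given numbers $\kappa_z\in[0,1/2]$, define $k$ media by replacing $Y_z$ with
\[
Y_z^i:=(1-\kappa_z)Y_z+i\kappa_z/k,\qquad i=1,\dots,k .
\]
By (H3), the density of $Y^i_z$ with respect to the law of $Y_z$ is
\[
(1+O(\kappa_z))\Big(1-\frac{\kappa'}y\Big)_+^2\Big(1-\frac{\kappa''}{1-y}\Big)_+^2,\qquad\kappa'=\frac{i\kappa_z}k,\quad\kappa''=\kappa_z-\kappa'.
\]
It differs from $1$ by at most $C\kappa_z/(y(1-y))$, so its second moment is at most $1+C\kappa_z^2$. The density of the $i$-th medium with respect to $\PP$ thus has second moment at most $\exp(C\sum_z\kappa_z^2)$.

Let $\gamma>0$ be small. We take $\kappa_z=0$ if $|\ep z-x_0|>2r_1$, and otherwise we choose as follows:
\[
\begin{array}{llll}
N=1:& r_1\text{ a small constant},&\kappa_z=\gamma\ep^{1/2},&\sum\kappa_z^2\le C\gamma^2;\\[2pt]
N=2:& r_1=\ep^{1/2},&\kappa_z=\dfrac{\gamma\ep}{\ep^{3/4}+|\ep z-x_0|},&\sum\kappa_z^2\le C\gamma^2|\log\ep|;\\[8pt]
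N\geq3:& r_1=\gamma\delta_\ep,&\kappa_z=1/2,&\sum\kappa_z^2\le C\gamma^N|\log\ep|.
\end{array}
\]

\smallskip
{\bf Step 2. At most one of the $k$ media belongs to $G$.}
Suppose that two of them do, and call them $\theta_-\le\theta_+$. By Lemma \ref{monlem}, $W_+\le W_-$. In what follows the constants may depend on $\gamma,k$ and $C_1$, but not on $c_*$ or $\ep$.

If $N\neq2$, we apply Lemma \ref{delaylem} once, with $r=r_1$ and $a=0$. The constant $S$ is provided by \eqref{wbound}. We have $\kappa r_1\geq c\delta_\ep$ in both cases.

If $N=2$, then $\theta_+-\theta_-\geq c\ep/r$ in $B_r(x_0)$ for every $r\in[\ep^{3/4},\ep^{1/2}]$, and \eqref{wbound} provides the same $S$ for all these radii. We apply the lemma successively along a geometric sequence of radii in this range. Each application increases the delay $a$ by $c\ep$, and the number of applications is at least $c|\log\ep|$.

In every dimension we thus find $c_1>0$ such that, with $H:=c_1\delta_\ep$,
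\[
W_+(t_0+H/2,x_0)\le W_-(t_0-H/2,x_0).
\]
But $R(t_0+H/2)-|x_0|\geq cH$ and $|x_0|-R(t_0-H/2)\geq cH$. If $c_*$ is small, the definition of $G$ shows that the left-hand side is positive and the right-hand side is zero. This is a contradiction.

\smallskip
{\bf Step 3. Conclusion.}
Choose $n$ points $x_0$ on the sphere of radius $R(3/2)$, at mutual distances larger than $4r_1$. We take $n=1$ if $N=1$, and $n\geq c\ep^{-1/2}$ if $N\geq2$. Let $\PP_i$ be the average, over these points, of the laws of the $i$-th modified medium. By Step 2,
\[
\sum_{i=1}^k\PP_i(G)\le1 .
\]
The densities attached to different points depend on disjoint sets of variables. Under $\PP$ they are therefore independent, with mean one. By the Cauchy--Schwarz inequality,
\[
|\PP_i(G)-\PP(G)|^2\le\frac1n\Big(\exp\big(C\textstyle\sum_z\kappa_z^2\big)-1\Big).
\]
If $\gamma$ is small, the right-hand side is at most $\alpha^2$ for all small $\ep$. We fix such a $\gamma$, and then choose $c_*$ as in Step 2. We conclude that $\PP(G)\le1/k+\alpha\le2\alpha$, which completes the proof of Theorem \ref{mainthm}. \qed

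\begin{thebibliography}{99}

\bibitem{ak} G. Aleksanyan and T. Kuusi, Quantitative homogenization for the obstacle problem and its free boundary, arXiv:2112.10879.

\bibitem{afs} L. Ambrosio, H. Frid and J. Silva, Multiscale Young measures in homogenization of continuous stationary processes in compact spaces and applications, \emph{J. Funct. Anal.} 256 (2009).

\bibitem{ag} A. Asselah and A. Gaudilli\`ere, Sublogarithmic fluctuations for internal DLA, \emph{Ann. Probab.} 41 (2013).

\bibitem{bc} P. B\'enilan and M. G. Crandall, Regularizing effects of homogeneous evolution equations, in \emph{Contributions to analysis and geometry}, Johns Hopkins Univ. Press, 1981.

\bibitem{cf} L. A. Caffarelli and A. Friedman, Regularity of the free boundary of a gas flow in an $n$-dimensional porous medium, \emph{Indiana Univ. Math. J.} 29 (1980).

\bibitem{cvw} L. A. Caffarelli, J. L. V\'azquez and N. I. Wolanski, Lipschitz continuity of solutions and interfaces of the $N$-dimensional porous medium equation, \emph{Indiana Univ. Math. J.} 36 (1987).

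\bibitem{ch} S. Chatterjee, A general method for lower bounds on fluctuations of random variables, \emph{Ann. Probab.} 47 (2019).

\bibitem{cil} M. G. Crandall, H. Ishii and P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, \emph{Bull. Amer. Math. Soc.} 27 (1992).

\bibitem{e} L. C. Evans, The perturbed test function method for viscosity solutions of nonlinear PDE, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 111 (1989).

\bibitem{fi} J. Fischer and J. Ingmanns, Quantitative homogenization of forced geometric motions through random fields of obstacles, arXiv:2603.12179.

\bibitem{fs} H. Frid and J. Silva, Homogenization of degenerate porous medium type equations in ergodic algebras, arXiv:1305.2185.

\bibitem{jls1} D. Jerison, L. Levine and S. Sheffield, Logarithmic fluctuations for internal DLA, \emph{J. Amer. Math. Soc.} 25 (2012).

\bibitem{jls2} D. Jerison, L. Levine and S. Sheffield, Internal DLA in higher dimensions, \emph{Electron. J. Probab.} 18 (2013).

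\bibitem{k} I. C. Kim, Error estimates on homogenization of free boundary velocities in periodic media, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009).

\bibitem{km1} I. C. Kim and A. Mellet, Homogenization of a Hele-Shaw problem in periodic and random media, \emph{Arch. Ration. Mech. Anal.} 194 (2009).

\bibitem{km2} I. C. Kim and A. Mellet, Homogenization of one-phase Stefan-type problems in periodic and random media, \emph{Trans. Amer. Math. Soc.} 362 (2010).

\bibitem{lsu} O. A. Lady\v zenskaja, V. A. Solonnikov and N. N. Ural'ceva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., 1968.

\bibitem{p} S. Patrizi, Stochastic homogenization of a porous-medium type equation, arXiv:2209.06342.

\bibitem{po} N. Po\v z\'ar, Long-time behavior of a Hele-Shaw type problem in random media, \emph{Interfaces Free Bound.} 13 (2011).

\bibitem{pv} N. Po\v z\'ar and G. T. T. Vu, Long-time behavior of the one-phase Stefan problem in periodic and random media, arXiv:1702.07119.

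\bibitem{sy} P. W. Shor and J. E. Yukich, Minimax grid matching and empirical measures, \emph{Ann. Probab.} 19 (1991).

\bibitem{v} J. L. V\'azquez, \emph{The porous medium equation. Mathematical theory}, Oxford Univ. Press, 2007.

\end{thebibliography}

\end{document}
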